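\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremintro}{Theorem}
\renewcommand*{\thetheoremintro}{\Alph{theoremintro}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\I}{\mathbf{i}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\OO}{\mathcal O}
\newcommand{\bk}{\mathbf k}
\newcommand{\ao}{a_\circ}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

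\title[Half-space Macdonald processes for all $q$ and $t$]{Half-space Macdonald processes: multi-point Laplace transforms and the Baik--Rains transition for all $q$ and $t$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Barraquand, Borodin and Corwin expressed a $(q,t)$-Laplace transform of the half-space Macdonald measure as a series of contour integrals. The $k$th term contains a cross term that can be as large as $e^{ck^2}$, and for this reason their asymptotic analysis remained formal. We give a formula for the joint transform at any number of points of a half-space Macdonald process, without assuming that the parameters are close to each other, and we control its cross term by an electrostatic inequality.

We deduce that for all $q,t\in[0,1)$ the first part of the process converges in finite-dimensional distributions to the half-space Airy process, boundary point included. On the boundary the fluctuations are GSE, GOE or Gaussian according as the boundary parameter is below, at or above $1$.
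\end{abstract}

\maketitle

\section{Introduction}

Half-space Macdonald processes were introduced by Barraquand, Borodin and Corwin \cite{BBC} as a common source for the solvable models of the Kardar--Parisi--Zhang (KPZ) class with a boundary. Their central result is a series of contour integrals for a $(q,t)$-Laplace transform of the first part of one partition \cite[Theorem B]{BBC}. A saddle point computation on the log-gamma degeneration of that series predicts the Baik--Rains phase transition. The computation remained formal, because the $k$th term contains a product over all pairs of integration variables, the \emph{cross term}, which can be as large as $e^{ck^2}$. In this paper we remove that obstacle for all fixed $q,t\in[0,1)$ and for any number of partitions.

We first recall what is known. The limit theorems below concern special values of $(q,t)$, and none of them is derived from the series.

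\begin{description}
\item[The Schur case] For $q=t$ the process is Pfaffian and describes last passage percolation. The transition on the boundary is due to Baik and Rains \cite{BR1,BR2}. Multi-point limits were found in \cite{SI,BBCS,BBNV}. The limiting line ensembles, and convergence to them, are in \cite{DY,DSY,DDY}; see also \cite{DZ}.
\item[The Hall--Littlewood case] For $q=0$, the length of the partition on the boundary was treated in \cite{BBCW,He} by matching it with a Pfaffian point process.
\item[The $q$-Whittaker case] For $t=0$, Imamura, Mucciconi and Sasamoto \cite{IMS} found a Fredholm Pfaffian for the first part on the boundary. They used it to prove the transition for the log-gamma polymer and the KPZ equation. For the polymer, tightness near the boundary is proved in \cite{BCD} and limits in the bulk in \cite{Zh}.
\item[Cross terms] Similar products appear in full-space two-point formulas \cite{NZ}. Dimitrov \cite{Dim} showed for Hall--Littlewood processes that Cauchy determinants can offset them, for two points and small parameters. This is the closest precedent for our method.
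\end{description}

\noindent To our knowledge, no limit theorem was available for the first part of a half-space Macdonald partition at generic $(q,t)$, even at one point. Our proofs have three ingredients.

\begin{description}
\item[Circular contours] We write the Noumi operator in infinitely many variables as a series of integrals over circles, a form that can be iterated. The derivation uses Borodin's observation \cite{Bor} that some Macdonald expectations do not depend on one of the two parameters. Related operator formulas are in \cite{FHHSY,BCGS,Kos}. The use of the identities of Ramanujan and Frobenius comes from \cite{IS}.
\item[An electrostatic inequality] We view the integration variables as charges. After symmetrization, the rational part of the integrand contains the square root of the Boltzmann weight of these charges and their images under $u\mapsto 1/u$. We show that this factor absorbs all the other pair interactions, whatever the values of $q$ and $t$. The basic tool is Onsager's smearing argument \cite{Ons}.
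\item[The boundary point] On the boundary, the limiting integrals need not converge absolutely. We move $n^{1/4}$ steps into the bulk, which costs nothing by interlacing, and we average over the spectral parameter.
\end{description}

\subsection{Half-space Macdonald measures and processes}

Let $P_{\la/\mu},Q_{\la/\mu}$ be the skew Macdonald functions \cite[Chapter VI]{Mac}. As in \cite{BBC}, put $\mathcal E_\la=\sum_{\mu'\text{ even}}b_\mu^{\rm el}Q_{\la/\mu}$, where the $b^{\rm el}_\mu$ are the coefficients of the Littlewood identity \cite[VI.7, Ex.~4]{Mac}. Let $\phi(x)=(tx;q)_\infty/(x;q)_\infty$. A \emph{nonnegative specialization} $X$ is given by summable parameters $\alpha_i,\beta_i,\gamma\ge0$ through
\[
\Pi(X;u)=\sum_{l\ge0}Q_{(l)}(X)u^l=e^{\gamma u}\prod_i\phi(\alpha_iu)(1+\beta_iu).
\]
We write $r(X)$ for the largest of the $\alpha_i$ and $\beta_i$, and $X+Y$ for the union of two specializations.

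Given nonnegative specializations $Y_1',\dots,Y_p'$, $X_2',\dots,X_p'$ and $X_p$, consider the probability measure
\begin{equation}\label{eq:process}
\PP(\la^1,\dots,\la^p)\propto\mathcal E_{\la^1}(Y_1')\prod_{j=2}^p\Big(\sum_\mu P_{\la^{j-1}/\mu}(X_j')\,Q_{\la^j/\mu}(Y_j')\Big)P_{\la^p}(X_p).
\end{equation}
This is the joint law of a half-space Macdonald process at $p$ vertices of its path, listed from the diagonal outwards. The law of $\la^j$ is the half-space Macdonald measure, proportional to $P_\la(X_j)\mathcal E_\la(Y_j)$, where
\[
X_j=X_p+\sum_{i>j}X_i',\qquad Y_j=Y_1'+\sum_{2\le i\le j}(X_i'+Y_i');
\]
see \cite[Section 2.3]{BBC}. We always assume that
\begin{equation}\label{eq:hyp}
r(X_1)<1\qquad\text{and}\qquad r(X_1)\,r(Y_p)<1 .
\end{equation}

\subsection{Computing expectations of observables}

For $q>0$ and $\zeta\in\C\setminus\R_{\le0}$, define
\[
\OO_\zeta(\la)=\prod_{i\ge1}\frac{(-\zeta q^{-\la_i}t^{i};q)_\infty}{(-\zeta q^{-\la_i}t^{i-1};q)_\infty},
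\qquad
\mathsf S_\zeta(z,w)=\sum_{l\in\Z}\frac{\zeta}{\zeta+q^{l+1}}\,\frac{w^l}{z^{l+1}}\quad(q<|w/z|<1).
\]
When $\zeta=q^{s+1/2}$ with $s\in\Z_{\ge0}$, we write $\OO_{[s]}$ for $\OO_\zeta$. For $q=0$ we allow only these values of $\zeta$, and we understand the definitions as limits. Then $\OO_{[s]}(\la)=\prod_{j>s}t^{\la_j'}$ and $\mathsf S_\zeta(z,w)=(w/z)^s/(z-w)$.

Let $\bk=(k_1,\dots,k_p)\in\Z_{\ge0}^p$ and $k=k_1+\dots+k_p$. We use $2k$ variables $z_i^j,w_i^j$, where $1\le j\le p$ and $1\le i\le k_j$. A generic one is called $u$. It has a \emph{level} $j(u)$ and a \emph{charge} $\eps_u$, equal to $+1$ for a $z$ and $-1$ for a $w$. Set
\[
F_j(u)=\frac{\Pi(X_j;u)}{\Pi(X_j+Y_j;1/u)},\qquad \mathsf C_j=\det\Big[\frac1{z_i^j-w_{i'}^j}\Big]_{i,i'=1}^{k_j}.
\]
The cross term, in which $\{u,u'\}$ runs over unordered pairs, is
\[
\mathcal X=\prod_{\{u,u'\}}\phi\Big(\frac1{uu'}\Big)^{\eps_u\eps_{u'}}\prod_{\eps_u=1}\phi(u^{-2})\prod_{j(u)<j(u')}\phi\Big(\frac u{u'}\Big)^{-\eps_u\eps_{u'}} .
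\]

\begin{theoremintro}\label{thm:A}
Let $q,t\in[0,1)$ and assume \eqref{eq:hyp}. Then $\EE\big[\prod_{j=1}^p\OO_{\zeta_j}(\la^j)\big]=\sum_{\bk}T_\bk$, where
\begin{equation}\label{eq:Tk}
T_\bk=\frac{(-1)^k}{k_1!\cdots k_p!}\oint\mathcal X\prod_{j=1}^p\bigg(\mathsf C_j\prod_{i=1}^{k_j}\mathsf S_{\zeta_j}(z_i^j,w_i^j)\frac{F_j(z_i^j)}{F_j(w_i^j)}\bigg)\prod_u\frac{\mathrm du}{2\pi\I}.
\end{equation}
The contours are positively oriented circles centered at $0$, with $q|z^j|<|w^j|$ and
\[
\max\{1,r(Y_p)\}<|w^1|<|z^1|<\dots<|w^p|<|z^p|<1/r(X_1).
\]
The series converges absolutely, and $|T_\bk|\le Ce^{-ck^2}$ for some $C,c>0$.
\end{theoremintro}

For $p=1$ and $X_1=(a_1,\dots,a_n)$, the expectation is the one in \cite[Theorem B]{BBC} divided by $(-\zeta t^n;q)_\infty$. That theorem requires the $a_i$ to be close to each other. Here the $a_i\in(0,1)$ are arbitrary, and if $Y_1$ has no $\beta$ parameters then \eqref{eq:hyp} says only that the measure exists.

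\subsection{Asymptotics}

Fix a nontrivial nonnegative specialization $\varrho$ with $r(\varrho)<1$, and write $\varrho^n$ for the union of $n$ copies of it. Let $\ao\ge0$ be a single variable, the \emph{boundary parameter}. We denote by $(\la^{n,m})_{m\ge0}$ the process along a horizontal line: in \eqref{eq:process}, all $X_j'$ are trivial, $X_p=\varrho^n$, and $\la^{n,m}$ is the partition with $Y_j=\ao+\varrho^m$. Thus $m$ is the distance to the boundary. Put
\[
H(\xi)=\log\Pi(\varrho;e^\xi),\qquad h_i=H^{(i)}(0),\qquad \delta=(h_3n)^{-1/3}.
\]
For example, if $\varrho$ is a single variable $a$, then $h_i=\sum_{l\ge1}\frac{1-t^l}{1-q^l}\,l^{i-1}a^l$.

Let $\mathcal A^\varpi$ be the \emph{half-space Airy process}. It is the top curve of the half-space Airy line ensemble \cite{DY} when $\varpi\in\R$, and of the pinned half-space Airy line ensemble \cite{DSY} when $\varpi=\infty$.

\begin{theoremintro}\label{thm:B}
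Let $q,t\in[0,1)$. Let $\ao$ and $m_1,\dots,m_p$ depend on $n$ in such a way that
\[
(1-\ao)/\delta\to\varpi\in(-\infty,\infty],\qquad h_2\delta^2m_j/2\to\tau_j,\qquad 0\le\tau_1<\dots<\tau_p<\infty .
\]
Then, as $n\to\infty$,
\[
\Big(\delta\big(\la_1^{n,m_j}-(2n+m_j)h_1\big)\Big)_{j=1}^p\Longrightarrow\big(\mathcal A^\varpi(\tau_j)-\tau_j^2\big)_{j=1}^p .
\]
\end{theoremintro}

On the boundary we obtain the whole phase diagram. The Tracy--Widom distributions are normalized as in \cite[Section 8.2]{BBC}.

\begin{theoremintro}\label{thm:C}
Let $q,t\in[0,1)$ and fix $0\le\ao<1/r(\varrho)$. As $n\to\infty$:
\begin{enumerate}
\item if $\ao<1$, then $\PP\big(\la_1^{n,0}\le2h_1n+x(h_3n)^{1/3}\big)\to F_{\rm GSE}(x)$;
\item if $\ao=1$, the same probability converges to $F_{\rm GOE}(x)$;
\item if $\ao=e^{r_*}>1$, then $(\la_1^{n,0}-\mu n)/(\nu\sqrt n)$ converges in law to a standard Gaussian, where $\mu=H'(r_*)+H'(-r_*)$ and $\nu^2=H''(r_*)-H''(-r_*)$.
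\end{enumerate}
\end{theoremintro}

For $t=0$ and $\varrho=(a)$, these theorems describe the $q$-PushTASEP with particle creation \cite[Section 4.3]{BBC}. For general $(q,t)$ we use no dynamics on the first part and no Gibbs property.

One expects all parts to converge jointly, and uniformly on compact sets, to the half-space Airy line ensemble. We do not prove this. Apart from Remark \ref{rem:second}, our results concern the finite-dimensional distributions of the first part. Our estimates are also not uniform as $q\to1$.

\subsection{Outline of the paper}

\begin{description}
\item[Section \ref{sec:background}] We collect notation and classical identities.
\item[Section \ref{sec:obs}] We derive the operator formula, bound the cross term, and prove Theorem \ref{thm:A}.
\item[Section \ref{sec:asymp}] We prove Theorems \ref{thm:B} and \ref{thm:C}.
\end{description}
Throughout, $C$ and $c$ are positive constants that may change from line to line. They never depend on $n$, $\bk$ or the integration variables.

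\section{Half-space Macdonald processes}\label{sec:background}

\subsection{Background on Macdonald symmetric functions}

A specialization $X$ of the algebra $\mathsf{Sym}$ of symmetric functions is determined by its power sums $p_l(X)$. We add and subtract specializations by adding and subtracting power sums. The \emph{dilation} $\xi\cdot X$ has power sums $\xi^lp_l(X)$. With $\kappa_l=(1-t^l)/(1-q^l)$, set
\begin{equation}\label{eq:PiPhi}
\Pi(X;Y)=\exp\sum_{l\ge1}\frac{\kappa_l}l\,p_l(X)p_l(Y),\qquad
\Phi(X)=\exp\sum_{l\ge1}\frac{\kappa_l}{2l}\big(p_l(X)^2-p_{2l}(X)\big).
\end{equation}
We use the following identities from \cite[VI.7]{Mac} and \cite[Section 2.2]{BBC}:
\begin{equation}\label{eq:identities}
\begin{gathered}
\sum_\la P_\la(X)Q_{\la/\mu}(Y)=\Pi(X;Y)P_\mu(X),\qquad \sum_\mu P_{\la/\mu}(X')P_\mu(X)=P_\la(X+X'),\\
\sum_\la P_\la(X)\mathcal E_\la(Y)=\Pi(X;Y)\Phi(X).
\end{gathered}
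\end{equation}

\subsection{The observable}

\begin{lemma}\label{lem:obs}
With the convention $0^0=1$, we have
\begin{equation}\label{eq:columns}
\OO_\zeta(\la)=\frac1{(-\zeta;q)_\infty}\prod_{j\ge1}\frac{1+\zeta q^{-j}t^{\la_j'}}{1+\zeta q^{-j}} .
\end{equation}
The function $\OO_\zeta$ is bounded. Moreover,
\begin{equation}\label{eq:indicator}
\frac{\mathbf 1_{\la_1\le s}}{(-q^{s-\la_1+1/2};q)_\infty}\le\OO_{[s]}(\la)\le\Big(\frac{1+t}2\Big)^{(\la_1-s)_+}.
\end{equation}
\end{lemma}

\begin{proof}
Adding the box $(i,j)$ to $\la$ multiplies $\OO_\zeta$ by $(1+\zeta q^{-j}t^i)/(1+\zeta q^{-j}t^{i-1})$. These factors telescope along each column, which gives \eqref{eq:columns}. For $j$ beyond some value that does not depend on $\la$, the $j$th factor has modulus at most $1$. Hence $\OO_\zeta$ is bounded.

For $\zeta=q^{s+1/2}$, all factors lie in $[0,1]$, and those with $s<j\le\la_1$ are at most $(1+t)/2$. For the lower bound, replace the numerators with $j\le\la_1$ by $1$.
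\end{proof}

\subsection{Determinants and Pfaffians}

Consider one level, with variables $z_1,\dots,z_k,w_1,\dots,w_k$. Cauchy's formula for $\mathsf C=\det[(z_i-w_{i'})^{-1}]$ reads $\mathsf C=\pm\prod_{\{u,u'\}}(u-u')^{\eps_u\eps_{u'}}$. Suppose that the variables lie on two circles with $|w|/|z|=x<1$. Expand the entries in geometric series, and apply the Cauchy--Binet formula and Hadamard's inequality. This gives
\begin{equation}\label{eq:cauchybound}
|\mathsf C|\le|z|^{-k}k^k\sum_{0\le l_1<\dots<l_k}x^{l_1+\dots+l_k}\le\Big(\frac{k}{|z|(1-x)}\Big)^kx^{k(k-1)/2}.
\end{equation}

Put $\sigma_l=\sum_i(z_i^l-w_i^l)$ for $l\in\Z$, and $\omega=\prod_iw_i/z_i$. Ramanujan's ${}_1\psi_1$ summation and Frobenius' elliptic Cauchy determinant (see \cite{IS}) state that
\begin{gather}
\mathsf S_\zeta(z,w)=\frac{\Theta_\zeta(w/z)}{z-w}\,\frac{(q;q)_\infty^2}{(qz/w;q)_\infty(qw/z;q)_\infty},\qquad
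\Theta_\zeta(x)=\frac{(-qx/\zeta;q)_\infty(-\zeta/x;q)_\infty}{(-q/\zeta;q)_\infty(-\zeta;q)_\infty},\label{eq:ram}\\
\det\big[\mathsf S_\zeta(z_i,w_{i'})\big]=\mathsf C\,\Theta_\zeta(\omega)\exp\Big(-\sum_{l\ge1}\frac{q^l}{l(1-q^l)}\,\sigma_l\sigma_{-l}\Big).\label{eq:frob}
\end{gather}
By the Jacobi triple product,
\begin{equation}\label{eq:theta}
|\Theta_\zeta(x)|\le C_\zeta\exp(C_\zeta\log^2|x|),\qquad\Theta_{q^{s+1/2}}(x)=x^s\Theta_{\sqrt q}(x).
\end{equation}
When $q=0$ we read $\Theta_{\sqrt q}=1$. Finally, Schur's Pfaffian identity is
\begin{equation}\label{eq:schur}
\operatorname{Pf}\Big[\frac{x_a-x_b}{1-x_ax_b}\Big]_{a,b=1}^{2k}=\prod_{a<b}\frac{x_a-x_b}{1-x_ax_b}.
\end{equation}

\section{Observables of half-space Macdonald processes}\label{sec:obs}

\subsection{The Noumi operator in infinitely many variables}

Define $\mathsf O_\zeta$ on $\mathsf{Sym}$ by $\mathsf O_\zeta P_\la=\OO_\zeta(\la)P_\la$. Let $\sigma^\pm$ be the specializations with $p_l(\sigma^\pm)=\sigma_{\pm l}$. For a function $\Psi$ of these, put
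\[
\mathsf M_\zeta[\Psi]=\sum_{k\ge0}\frac{(-1)^k}{k!}\oint\Psi\,\mathsf C\prod_{i=1}^k\mathsf S_\zeta(z_i,w_i)\frac{\mathrm dz_i\,\mathrm dw_i}{(2\pi\I)^2},
\]
on circles with $x=|w|/|z|\in(q,1)$. By \eqref{eq:cauchybound}, the $k$th term integrates $\Psi$ against a measure of total variation at most $C^kx^{k^2/2}$. The constant depends on the radii only through $x$.

\begin{proposition}\label{prop:operator}
For $G\in\mathsf{Sym}$ we have, as formal power series in the $p_l(X)$,
\begin{equation}\label{eq:operator}
(\mathsf O_\zeta G)(X)=\mathsf M_\zeta\big[\Pi(X;\sigma^+)\,G(X-\sigma^-)\big].
\end{equation}
\end{proposition}

\begin{proof}
Assume $q>0$. The case $q=0$ follows by letting $q\to0$ with $\zeta=q^{s+1/2}$ and fixed contours. Regard
\[
\mathsf D=\Pi(X;Y)^{-1}\sum_\la\OO_\zeta(\la)P_\la(X)Q_\la(Y)
\]
as a formal power series in the variables $\kappa_lp_l(X)$ and $\kappa_lp_l(Y)$.

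We claim that its coefficients do not depend on $t$. Substitute $\kappa_lp_l(X)=(-1)^{l-1}p_l(x_1,\dots,x_L)$, and likewise $y_1,\dots,y_L$ for $Y$. By duality \cite[VI (5.1)]{Mac}, $P_\la(X)Q_\la(Y)$ becomes $Q_{\la'}(x;t,q)P_{\la'}(y;t,q)$, which vanishes unless $\la_1\le L$. For such $\la$, \eqref{eq:columns} gives
\[
(-\zeta q^{-L};q)_\infty\,\OO_\zeta(\la)=\prod_{j=1}^L\big(1+\zeta q^{-L}\,t^{\la_j'}q^{L-j}\big).
\]
By \cite[VI (4.15)]{Mac}, this is the eigenvalue on $P_{\la'}(y;t,q)$ of the Macdonald difference operator
\[
\sum_{J\subset\{1,\dots,L\}}(\zeta q^{-L})^{|J|}q^{\binom{|J|}2}\prod_{j\in J,\,j'\notin J}\frac{qy_j-y_{j'}}{y_j-y_{j'}}\prod_{j\in J}\mathbf T_{t,y_j},
\]
where $\mathbf T_{t,y_j}$ replaces $y_j$ by $ty_j$. The function $\Pi(X;Y)$ becomes $\prod_{i,j}(qx_iy_j;t)_\infty/(x_iy_j;t)_\infty$. The shift $\mathbf T_{t,y_j}$ multiplies it by $\prod_i(1-x_iy_j)/(1-qx_iy_j)$, which is free of $t$. Since $L$ is arbitrary, the claim follows.

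We may therefore compute $\mathsf D$ at $t=q$. Take for $X$ and $Y$ finitely many small positive variables. Then $\mathsf D$ is the expectation under the Schur measure of $\prod_i(1-f(\la_i-i))$, where $f(l)=\zeta/(\zeta+q^{l+1})$. By Okounkov's theorem \cite{Ok}, the points $\la_i-i$ form a determinantal process with kernel
\[
K(l,l')=\oint\!\!\oint_{|w|<|z|}\frac{\Pi(X;z)\,\Pi(Y;1/w)}{\Pi(X;w)\,\Pi(Y;1/z)}\,\frac{w^{l'}z^{-l-1}}{z-w}\,\frac{\mathrm dz\,\mathrm dw}{(2\pi\I)^2}.
\]
Hence $\mathsf D=\sum_k\frac{(-1)^k}{k!}\sum_{l_1,\dots,l_k}\prod_if(l_i)\det[K(l_i,l_{i'})]$. Summing over the $l_i$ under the integrals, we find
\[
\mathsf D=\mathsf M_\zeta\big[\Pi(X;\sigma^+)/\Pi(Y;\sigma^-)\big].
\]
Both sides are analytic near $X=Y=0$, so this is an identity of formal series. The right side depends on $t$ only through $\kappa_lp_l(X)$ and $\kappa_lp_l(Y)$, so the identity holds for every $t$. Multiply it by $\Pi(X;Y)$, use $\Pi(X-\sigma^-;Y)=\sum_\la P_\la(X-\sigma^-)Q_\la(Y)$, and compare the coefficients of $Q_\la(Y)$.
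\end{proof}

\subsection{The cross term}

We return to $p$ levels. Let $\sigma_l^j$ and $\omega_j$ be the quantities $\sigma_l$ and $\omega$ formed from level $j$, and now put $\sigma_l=\sum_j\sigma_l^j$. Since $\log\phi(x)=\sum_l\kappa_lx^l/l$, we have
\begin{equation}\label{eq:logX}
\log\mathcal X=\sum_{l\ge1}\frac{\kappa_l}l\,\mathcal Q_l,\qquad\mathcal Q_l=\tfrac12\sigma_{-l}^2+\tfrac12\sigma_{-2l}-\sum_{i<j}\sigma_l^i\sigma_{-l}^j .
\end{equation}
Fix an order on the variables and define
\[
\mathcal P=\prod_{\{u,u'\}}\Big(\frac{u-u'}{uu'-1}\Big)^{\eps_u\eps_{u'}},\qquad
\mathcal R=\exp\sum_{l\ge1}\frac1l\Big((\kappa_l-1)\mathcal Q_l-\frac{q^l}{1-q^l}\sum_j\sigma_l^j\sigma_{-l}^j\Big).
\]
Let $\mathcal X_0$ be $\mathcal X$ with $\phi(x)$ replaced by $1/(1-x)$. Each level has total charge zero, so Cauchy's formula gives
\[
\mathcal X_0\prod_j\mathsf C_j=\pm\mathcal P\prod_uu^{-1}\prod_{\eps_u=1}(1-u^{-2})^{-1}.
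\]
Antisymmetrize \eqref{eq:Tk} in the $w$ variables of each level and apply \eqref{eq:frob}. For contours in a thin annulus we obtain
\begin{equation}\label{eq:sym}
T_\bk=\frac{\pm1}{\prod_jk_j!^2}\oint\mathcal P\,\mathcal R\prod_j\mathsf C_j\,\Theta_{\zeta_j}(\omega_j)\prod_{\eps_u=1}\frac1{1-u^{-2}}\prod_uF_{j(u)}(u)^{\eps_u}\frac{\mathrm du}{2\pi\I u},
\end{equation}
with a sign that depends only on $\bk$.

The next lemma is classical \cite{Ons}. Write $(g,g')=\frac1{2\pi}\int_\C\nabla g\cdot\nabla g'$.

\begin{lemma}\label{lem:onsager}
Consider $N$ charges $\eps_u=\pm1$ at points $u\in\C$, of total charge zero. Assume that opposite charges are at distance at least $2\eta$. Let $\mathfrak m$ be the signed measure obtained by spreading each charge uniformly on the circle of radius $\eta$ around it. Then there is a number $E\ge0$ such that
\[
\prod_{\{u,u'\}}|u-u'|^{\eps_u\eps_{u'}}\le\eta^{-N/2}e^{-E/2}\qquad\text{and}\qquad\sum_i\frac{(\int g_i\,\mathrm d\mathfrak m)^2}{(g_i,g_i)}\le E
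\]
for every orthogonal family of bounded real Lipschitz functions $g_i$ with $0<(g_i,g_i)<\infty$.
\end{lemma}

\begin{proof}
Let $V=-\log|\cdot|*\mathfrak m$ and $E=\int V\,\mathrm d\mathfrak m$. We have $-\Delta V=2\pi\mathfrak m$, and $\nabla V=O(|u|^{-2})$ at infinity. Hence $E=(V,V)$ and $\int g\,\mathrm d\mathfrak m=(g,V)$, and the second claim is Bessel's inequality.

Each circle contributes $\log(1/\eta)$ to $E$ through its interaction with itself. The average of $\log|x-y|$ over the circles around $u$ and $u'$ is at least $\log|u-u'|$, by subharmonicity. It equals $\log|u-u'|$ for opposite charges, since their discs do not overlap. Thus $E\le N\log(1/\eta)-2\sum_{\{u,u'\}}\eps_u\eps_{u'}\log|u-u'|$.
\end{proof}

We can now state the main estimate. The factor $\mathcal R$ alone can be of size $e^{ck^2}$. In the product $\mathcal{PR}$, the coefficient of $k^2$ is quadratic in the width of the annulus, while the gain in \eqref{eq:cauchybound} is linear in it.

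\begin{proposition}\label{prop:key}
Fix $q,t,p$, $r_0\ge1$ and $B_0>0$. There exist $\delta_0,C>0$ with the following property. Let $0<\eta\le\delta\le\delta_0$. Assume that all variables satisfy $\big|\log|u|-\log r_0\big|\le B_0\delta$ and $|u|\ge1+\eta$, and that $|u-u'|\ge\eta$ whenever $\eps_u\ne\eps_{u'}$. Then
\[
|\mathcal P\,\mathcal R|\le(C/\eta)^k\exp(C\delta^2k^2).
\]
\end{proposition}

\begin{proof}
Let $\hat\sigma_l^j=\sum_{j(u)=j}\eps_u(u/|u|)^l$ and $\hat\sigma_l=\sum_j\hat\sigma_l^j$. Put
\[
N_l=|\hat\sigma_l|^2-r_0^{-2l}\Re(\hat\sigma_l^2)=(1-r_0^{-2l})(\Re\hat\sigma_l)^2+(1+r_0^{-2l})(\Im\hat\sigma_l)^2\ge0 .
\]

\textbf{Step 1: the factor $\mathcal R$.} Let $\gamma_l=(q^l+t^l)/(1-q^l)$. This number bounds both $|\kappa_l-1|$ and $q^l/(1-q^l)$. The terms $\sigma_{-2l}$ therefore contribute at most $Ck$ to $\log|\mathcal R|$.

In the quadratic terms, replace $\sigma_l^j$ by $r_0^l\hat\sigma_l^j$ and $\sigma_{-l}^j$ by $r_0^{-l}\overline{\hat\sigma_l^j}$. The real part of the $l$th bracket becomes
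\[
-\frac{q^l}{1-q^l}\sum_j|\hat\sigma_l^j|^2+\frac{\kappa_l-1}2\Big(\sum_j|\hat\sigma_l^j|^2-N_l\Big)=-\frac{\gamma_l}2\sum_j|\hat\sigma_l^j|^2+\frac{1-\kappa_l}2N_l .
\]
With $e_l=Cl\delta k\,e^{Cl\delta}$, the error made in this replacement is at most
\[
C\gamma_l\Big(e_l\sum_j|\hat\sigma_l^j|+e_l^2\Big)\le\frac{\gamma_l}2\sum_j|\hat\sigma_l^j|^2+C\gamma_le_l^2 .
\]
The $\gamma_l$ decay geometrically, and $1-\kappa_l\le t^l$. Hence, for small $\delta_0$,
\begin{equation}\label{eq:Rbound}
\log|\mathcal R|\le Ck+C\delta^2k^2+\sum_{l\ge1}\frac{t^l}{2l}N_l .
\end{equation}

\textbf{Step 2: the factor $\mathcal P$.} Place the charge $\eps_u$ at $u$ and the charge $-\eps_u$ at $1/u$. For these $4k$ charges, the product in Lemma \ref{lem:onsager} equals $|\mathcal P|^2\prod_u|u-1/u|^{-1}$. Opposite charges are at distance at least $2c\eta$. Smearing at radius $c\eta$, we get
\begin{equation}\label{eq:Pbound}
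|\mathcal P|\le(C/\eta)^ke^{-E/4}.
\end{equation}

To bound $E$ from below, let $x_0=\log r_0$ and $\psi_l^\pm(x)=e^{-l|x-x_0|}\pm e^{-l|x+x_0|}$. We use the test functions
\[
g_l^+(e^{x+\I\theta})=\psi_l^+(x)\sin l\theta,\qquad g_l^-(e^{x+\I\theta})=\psi_l^-(x)\cos l\theta,
\]
omitting $g_l^-$ if $r_0=1$. They are orthogonal. From $(l^2-\partial_x^2)\psi_l^\pm=2l(\delta_{x_0}\pm\delta_{-x_0})$ we get $(g_l^\pm,g_l^\pm)=2l(1\pm r_0^{-2l})$. They are odd under $u\mapsto1/u$, and they are $Cl$-Lipschitz near the charges. Therefore
\[
\int g_l^+\mathrm d\mathfrak m=2(1+r_0^{-2l})\Im\hat\sigma_l+O(l\delta k),\qquad
\int g_l^-\mathrm d\mathfrak m=2(1-r_0^{-2l})\Re\hat\sigma_l+O(l\delta k).
\]
For real $A,e$ we have $t^l(A+e)^2\le A^2+t^le^2/(1-t)$. Lemma \ref{lem:onsager} now gives
\[
\sum_{l\ge1}\frac{2t^l}lN_l\le E+C\delta^2k^2 .
\]
Combining this with \eqref{eq:Rbound} and \eqref{eq:Pbound} proves the proposition.
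\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}

\textbf{Step 1: convergence.} The integrand in \eqref{eq:Tk} is holomorphic, and the admissible log-radii form a convex set. Hence $T_\bk$ does not depend on the radii. Choose $r_0$ strictly between $\max\{1,r(Y_p)\}$ and $1/r(X_1)$, and take the radii $r_0e^\delta,\dots,r_0e^{2p\delta}$. By \eqref{eq:sym}, Proposition \ref{prop:key}, \eqref{eq:cauchybound} and \eqref{eq:theta},
\[
|T_\bk|\le C_\delta^{k+1}\exp\big(C\delta^2k^2-\delta k^2/(2p)\big),
\]
where $C$ does not depend on $\delta$. For small $\delta$ this is the claimed bound.

Now dilate $X_p,X_2',\dots,X_p'$ by a complex number $\xi$. The bound is uniform for $\xi$ in a disc of radius slightly larger than $1$, so $\sum_\bk T_\bk$ is analytic there. The expectation is analytic there too. Indeed, the weights in \eqref{eq:process} are summable power series in $\xi$ with nonnegative coefficients, the observables are bounded, and the normalizing constant is a product of factors \eqref{eq:PiPhi} and so has no zero. It is therefore enough to treat small $\xi>0$.

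\textbf{Step 2: iterating the operator.} Let $G_1=\Pi(\,\cdot\,;Y_1')\Phi$ and $(\mathsf U_jG)(X)=\Pi(X;Y_j')G(X+X_j')$. By \eqref{eq:identities}, the expectation multiplied by the normalizing constant equals
\begin{equation}\label{eq:iterate}
\big(\mathsf O_{\zeta_p}\mathsf U_p\cdots\mathsf O_{\zeta_2}\mathsf U_2\,\mathsf O_{\zeta_1}G_1\big)(X_p).
\end{equation}
We must check that \eqref{eq:operator} can be applied to these infinite series.

Let $\mathcal B_{K,R}$ be the set of specializations with $|p_l(X)|\le KR^{-l}$ for all $l$. Call a series $G=\sum_dG_d$ of homogeneous symmetric functions \emph{$(R,\eta)$-tame} if $\sum_d|G_d(X)|\le Ce^{\eta K^2}$ for all $K$ and all $X\in\mathcal B_{K,R}$. By \eqref{eq:PiPhi}, for any $\eta>0$ the series $\Phi$ is $(R,\eta)$-tame once $R$ is large. Let $G$ be $(R,\eta)$-tame.
\begin{itemize}
\item If $R>r(Y)$, then $\Pi(\,\cdot\,;Y)G$ is $(R,2\eta)$-tame, by \eqref{eq:PiPhi}.
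\item If $X'\in\mathcal B_{K',R}$ for some $K'$, then $G(\,\cdot+X')$ is $(2R,2\eta)$-tame. This follows from Cauchy's estimates for $\xi'\mapsto G(\xi'\cdot X+X')$ on $|\xi'|\le2$.
\item Take $|w|=R$ and $|z|=R/x$ with $x=(1+q)/2$. Let $X\in\mathcal B_{K,R'}$ with $R'$ large. Then $X-\sigma^-\in\mathcal B_{K+2k,R}$, and the absolute values of the homogeneous parts of $\Pi(X;\sigma^+)$ sum to at most $e^{\eta(K^2+k^2)}$. So the integrand in \eqref{eq:operator}, summed in absolute value over the $G_d$, is at most $Ce^{3\eta K^2+9\eta k^2}$. Suppose that $9\eta<\frac12\log(1/x)$. By the total variation bound, \eqref{eq:operator} then holds for $G$ and $X$ with absolute convergence, and $\mathsf O_\zeta G$ is $(R',3\eta)$-tame.
\end{itemize}
Start from $\eta$ small enough, depending on $p$, and then take $\xi$ small. We may apply \eqref{eq:operator} $p$ times in \eqref{eq:iterate}, on widely separated pairs of circles. The same bounds hold with absolute values inside all sums and integrals, so Fubini's theorem applies. The result is $\mathsf M_{\zeta_p}\cdots\mathsf M_{\zeta_1}$ applied to
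\[
\Phi\Big(X_1-\sum_i\sigma^{i,-}\Big)\prod_j\Pi\Big(X_j-\sum_{i>j}\sigma^{i,-};\sigma^{j,+}\Big)\,\Pi\Big(X_j-\sum_{i\ge j}\sigma^{i,-};Y_j'\Big).
\]
The normalizing constant is the value of this expression when all $\sigma$ vanish. Note that $X_1+Y_1'+\dots+Y_j'=X_j+Y_j$. By \eqref{eq:PiPhi} and \eqref{eq:logX}, the ratio of the expression to the normalizing constant is $\mathcal X\prod_uF_{j(u)}(u)^{\eps_u}$. This is \eqref{eq:Tk}. \qed

\section{Airy, Tracy--Widom and Gaussian asymptotics}\label{sec:asymp}

\subsection{Preliminaries}

To identify the limit we use the following known result for $q=t=0$. It is proved in \cite{DY} for $\varpi\in\R$ and in \cite{DDY} for $\varpi=\infty$. The last sentence is due to Baik and Rains \cite{BR1,BR2}.

\begin{theorem}\label{thm:known}
Let $q=t=0$ and $\varrho=(a)$ with $0<a<1$. Let $\ao=1-\varpi\delta$ if $\varpi\in\R$, and $\ao=0$ if $\varpi=\infty$. The linear interpolation of $h_2\delta^2m/2\mapsto\delta(\la_1^{n,m}-(2n+m)h_1)$ converges in law, uniformly on compact subsets of $[0,\infty)$, to $\tau\mapsto\mathcal A^\varpi(\tau)-\tau^2$. The variables $\mathcal A^\infty(0)$ and $\mathcal A^0(0)$ have distribution functions $F_{\rm GSE}$ and $F_{\rm GOE}$.
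\end{theorem}

For the process $\la^{n,m_j}$, the functions in Theorem \ref{thm:A} are
\begin{equation}\label{eq:F}
F_j(e^\xi)=\frac{\exp\big(nH(\xi)-(n+m_j)H(-\xi)\big)}{\phi(\ao e^{-\xi})}.
\end{equation}

\begin{lemma}\label{lem:H}
For real $r<-\log r(\varrho)$ and $0<|\theta|\le\pi$, we have
\[
\Re H'(r+\I\theta)<H'(r),\qquad \Re H(r+\I\theta)<H(r),\qquad H''(r)>0,\qquad H'''(r)>0 .
\]
\end{lemma}

\begin{proof}
The second and third claims follow from the first and fourth by integrating from $r=-\infty$. Each $\alpha_i$, and $\gamma$, contributes to $H$ a power series in $e^\xi$ with nonnegative coefficients and a positive linear term. For these the claims are clear.

A parameter $\beta_i$ contributes $\log(1+\beta_ie^\xi)$. With $b=\beta_ie^r\in(0,1)$, the real part of its derivative is $\frac12-\frac{1-b^2}{2|1+be^{\I\theta}|^2}$, which is largest only at $\theta=0$. Its third derivative at $\theta=0$ is $b(1-b)/(1+b)^3>0$.
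\end{proof}

\subsection{The critical and subcritical regimes}\label{sec:critical}

We work under the assumptions of Theorem \ref{thm:B}. Until Section \ref{sec:proofB} we also assume that $m_1\ge n^{1/4}$. For $x\in\R^p$, put $s_j=\lfloor(2n+m_j)h_1+x_j/\delta\rfloor$ and $L=\lceil1/\delta\rceil$, and define
\[
E_n(x)=\frac1L\sum_{l=0}^{L-1}\EE\Big[\OO_{[s_1+l]}(\la^{n,m_1})\prod_{j\ge2}\OO_{[s_j]}(\la^{n,m_j})\Big].
\]

\begin{proposition}\label{prop:universal}
$E_n(x)$ converges to a continuous function $\mathcal F(x)$. This function depends on $\varpi$ and $\tau_1,\dots,\tau_p$, but not on $q$, $t$ or $\varrho$.
\end{proposition}

By Theorem \ref{thm:A} and \eqref{eq:theta}, we have $E_n(x)=\sum_\bk\bar T_\bk$. Here $\bar T_\bk$ is given by \eqref{eq:sym} with three changes: $\Theta_{\zeta_j}$ is replaced by $\Theta_{\sqrt q}$, $F_j(u)$ is replaced by $F_j(u)u^{-s_j}$, and there is an extra factor
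\[
D=\frac1L\sum_{l=0}^{L-1}\omega_1^l .
\]

\subsubsection*{Contours}
For $i=0,1$ let $A_i(\theta)=H^{(i)}(0)-\Re H^{(i)}(\I\theta)$. By Lemma \ref{lem:H}, $A_i$ is positive for $0<|\theta|\le\pi$, and $A_i(\theta)\sim h_{i+2}\theta^2/2$ at $0$. Hence $\chi=h_3A_0/(h_2A_1)$ is smooth, even, periodic and positive, with $\chi(0)=1$.

Fix $B\ge1$ with $B+\varpi>0$, and put $v(y)=B/(1+y^2)$. For $b\ge0$, define the closed curve
\[
\Gamma_b=\big\{e^{\delta U}:\ U=v(y)+b\chi(\delta y)+\I y,\ |y|\le\pi/\delta\big\}.
\]
Choose numbers with
\[
0=b_1\le\tau_1<b_1'<b_2<\tau_2<b_2'<\dots<b_p<\tau_p<b_p' .
\]
We integrate $w^j$ over $\Gamma_{b_j}$ and $z^j$ over $\Gamma_{b_j'}$.

These curves are reached from the circles of radii $e^{\delta(B+b)}$ by interpolating $\Re U$ linearly. During the deformation the curves stay disjoint, outside the unit circle and within $O(\delta)$ of it, and they enclose $\ao$. So for large $n$ no pole is crossed. In the coordinate $U$ the curves are uniformly Lipschitz graphs, so two of them are at distance at least $c\delta$. We write $y_u$ for the coordinate $y$ of a variable $u$. We also write $\br y=1+|y|$, and $\|y\|$ for the distance from $y$ to $(2\pi/\delta)\Z$.

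\begin{lemma}\label{lem:onebody}
For $z=e^{\delta Z}\in\Gamma_{b_j'}$, $w=e^{\delta W}\in\Gamma_{b_j}$ and large $n$,
\[
\Big|\frac{F_j(z)z^{-s_j}}{F_j(w)w^{-s_j}}\Big|\le C\exp(-cy_z^2-c_jy_w^2),
\]
where $c_j=c$ for $j\ge2$ and $c_1=cm_1\delta^2$. The ratio converges to $f_j(Z)/f_j(W)$ locally uniformly in $(y_z,y_w)$, where
\[
f_j(U)=(U+\varpi)\exp\big(U^3/3-\tau_jU^2-x_jU\big).
\]
The factor $U+\varpi$ is omitted if $\varpi=\infty$. The bound is locally uniform in $x$.
\end{lemma}

\begin{proof}
Let $G_j(\xi)=n(H(\xi)-H(-\xi))-m_j(H(-\xi)-H(0))-(2n+m_j)h_1\xi$. By \eqref{eq:F}, up to a constant factor that cancels in the ratio,
\[
F_j(u)u^{-s_j}=\exp\big(G_j(\delta U)-(x_j+O(\delta))U\big)/\phi(\ao/u),
\]
where the $O(\delta)$ is real. Taylor expansion gives $G_j(\delta U)\to U^3/3-\tau_jU^2$. For $r=O(\delta)$, expanding in $r$ gives, uniformly in $\theta$,
\[
\Re G_j(r+\I\theta)=m_jA_0(\theta)-(2n+m_j)\,r\,A_1(\theta)+O(1).
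\]
On $\Gamma_b$ we have $\theta=\delta y$ and $r=\delta v(y)+\delta b\chi(\theta)$. The term $\delta v(y)$ contributes $O(n\delta^3v(y)y^2)=O(1)$. By the definitions of $\chi$ and $\delta$,
\[
\Re G_j(\delta U)=\frac{2A_0(\delta y)}{h_2\delta^2}\Big(\frac{h_2\delta^2m_j}2-b\Big(1+\frac{m_j}{2n}\Big)\Big)+O(1).
\]
The prefactor is comparable to $y^2$. The choice of $b_j$ and $b_j'$ now gives the Gaussian factors.

It remains to treat the boundary factor. The function $(1-x)\phi(x)$ is holomorphic and nonzero near the closed unit disc. Since $B+\varpi>0$, we have $|w-\ao|\ge c(\delta+|1-\ao|)$. Also $|z-\ao|\le|1-\ao|+C\delta\br{y_z}$. Hence $\phi(\ao/w)/\phi(\ao/z)$ is at most $C\br{y_z}$ in modulus. It converges to $(Z+\varpi)/(W+\varpi)$, or to $1$ if $\varpi=\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:universal}]
On the contours, $\big|\log|\omega_j|\big|\le C\delta k$. Hence $|D|\le C^k$ and $|\Theta_{\sqrt q}(\omega_j)|\le Ce^{C\delta^2k^2}$.

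\textbf{Step 1: the terms with $k>n^{1/5}$.} The contours are at distance at least $c\delta^3$ from the unit disc. Proposition \ref{prop:key}, with $r_0=1$ and $\eta=c\delta^3$, gives $|\mathcal{PR}|\le n^{Ck}e^{C\delta^2k^2}$.

We bound $\mathsf C_j$ by Lemma \ref{lem:onsager}. For $R\ge1$, let $\Gamma^R$ be the part of $\Gamma_{b_j'}$ with $|y|\le R$, and let $N_R$ be the number of variables $z_i^j$ on it. For a small constant $c_0$, smear at radius $c_0\delta/2$ and use the test function $g=(1-\operatorname{dist}(\cdot,\Gamma^R)/(c_0\delta))_+$. It vanishes on the smeared negative charges, so $\int g\,\mathrm d\mathfrak m\ge N_R/2$. Its support has area at most $C\delta^2R$, so $(g,g)\le CR$. Therefore
\[
|\mathsf C_j|\le(C/\delta)^{k_j}\exp(-cN_R^2/R).
\]
Take the geometric mean of this bound for $R=\pi/\delta$ and for $R=k_j^{1/3}$. For the second value of $R$, either $N_R\ge k_j/2$, or the $z_i^j$ satisfy $\sum_iy_{z_i^j}^2\ge k_j^{5/3}/2$. Together with Lemma \ref{lem:onebody}, this yields
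\[
|\bar T_\bk|\le n^{Ck}\exp\big(C\delta^2k^2-c\delta k^2-ck^{5/3}\big).
\]
The sum of these bounds over $k>n^{1/5}$ tends to $0$.

\textbf{Step 2: a uniform bound for $1\le k\le n^{1/5}$.} Call the variables $w_i^1$ \emph{slow} and all the others \emph{fast}. We bound the factors of the integrand one by one. The $2k$ powers of $\delta$ coming from $\mathrm du/u=\delta\,\mathrm dU$ are assigned to the determinants $\mathsf C_j$ and to the factors $(1-z^{-2})^{-1}$. Note that $\delta/|1-z^{-2}|\le C$.

\emph{The factor $\mathcal R$.} Let $S=\sum_u\br{y_u}$. Each level is neutral, so $|\sigma_{\pm l}^j|\le Cle^{Cl\delta}\delta S$. Hence
\begin{equation}\label{eq:Rsmall}
|\log\mathcal R|\le C\delta S+C\delta^2S^2\le Ck+Ck\delta^2\sum_uy_u^2 .
\end{equation}
Since $k\le n^{1/5}=o(m_1)$, the last term is absorbed by the Gaussian factors of Lemma \ref{lem:onebody}. The fast variables keep a factor $e^{-cy^2}$, which will absorb any fixed power of $\br y$.

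\emph{The factor $\mathcal P$.} Apply \eqref{eq:schur} to the variables $u^{\eps_u}$. It shows that $|\mathcal P|$ is at most the sum, over the $(2k-1)!!$ perfect matchings of the variables, of the products of the entries
\[
e(u,u')=\Big|\frac{u-u'}{uu'-1}\Big|^{\eps_u\eps_{u'}}.
\]
The quantities $|u-u'|$ and $|u'-1/u|$ differ by at most $|u-1/u|\le C\delta\br{y_u}$. If $u$ is fast, the denominator of $e(u,u')$ is at least $c\delta$, so $e(u,u')\le C\br{y_u}$. If both variables are slow, with coordinates $y$ and $y'$, then $|uu'-1|\ge c\delta(\|y+y'\|+v(y))$. In that case
\[
e(u,u')\le CM(y,y'),\qquad M(y,y')=1+\frac{\br y}{\|y+y'\|+v(y)} .
\]

\emph{The determinants.} For $j\ge2$, Hadamard's inequality gives $\delta^{k_j}|\mathsf C_j|\le C^{k_j}k^{k_j/2}$. For $j=1$, write
\[
\frac1{z-w}=\frac1{1-w}+\frac{1-z}{(z-w)(1-w)} .
\]
We have $|1-w|\ge c\delta\br{y_w}$ and $|z-w|\ge c\delta\br{y_w}/\br{y_z}$. So the two terms are at most $C\delta^{-1}\br{y_w}^{-1}$ and $C\delta^{-1}\br{y_z}^2\br{y_w}^{-2}$. The first term is a matrix of rank one, so it occupies at most one column when we expand the determinant by multilinearity. If $k_1\ge1$, let $w_*$ be a slow variable with the largest $|y|$. Hadamard's inequality gives
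\[
\delta^{k_1}|\mathsf C_1|\le C^kk^{k_1/2}\,\br{y_{w_*}}\prod_{i=1}^{k_1}\br{y_{z_i^1}}^2\br{y_{w_i^1}}^{-2}.
\]

\emph{The factor $D$.} Let $\Sigma=\|\sum_{j(u)=1}\eps_uy_u\|$. Summing the geometric series gives $|D|\le C^k/\br\Sigma$. By the triangle inequality for $\|\cdot\|$, we have $\br{y_{w_*}}\le2k\br\Sigma\prod_{u\ne w_*}\br{y_u}$. Hence
\[
\br{y_{w_*}}\,|D|\le C^k\prod_u\br{y_u}^{1/2}.
\]

Altogether, with respect to $\prod_u\mathrm dy_u$, the integrand of $\bar T_\bk$ is at most
\begin{equation}\label{eq:majorant}
\frac{C^kk^{k/2}}{k!^2}\prod_{u\text{ fast}}e^{-cy_u^2}\prod_{u\text{ slow}}\br{y_u}^{-3/2}\sum_{\text{matchings}}\ \prod_{\text{slow pairs}}M(y_u,y_{u'}).
\end{equation}
Consider the integral of $\br y^{-3/2}\br{y'}^{-3/2}M(y,y')$ over $[-\pi/\delta,\pi/\delta]^2$. Where $\|y+y'\|\ge\br y/2$, we have $M\le3$. Elsewhere $\br{y'}$ is comparable to $\br y$, and integrating over $y'$ gives at most $C\br y^{-2}\log(2\br y)$. So this integral is bounded uniformly in $n$, and the region $\max\{|y|,|y'|\}\ge R$ contributes $O(R^{-1/2})$.

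It follows that $|\bar T_\bk|\le C^k/\sqrt{k!}$. It also follows that, for fixed $\bk$, the region where some $|y_u|$ exceeds $R$ contributes $O(R^{-1/2})$, uniformly in $n$.

\textbf{Step 3: the limit.} For fixed $\bk$ and bounded $y_u$, we have $\Theta_{\sqrt q}(\omega_j)\to1$, and $\mathcal R\to1$ by the first inequality in \eqref{eq:Rsmall}. The other factors converge by Lemma \ref{lem:onebody} and by inspection. By Steps 1 and 2, $E_n(x)$ converges to
\begin{multline*}
\mathcal F(x)=\sum_\bk\frac{(-1)^k}{\prod_jk_j!^2}\int\frac{1-e^{-\Delta}}\Delta\prod_j\det\Big[\frac1{Z_i^j-W_{i'}^j}\Big]^2\\
\times\frac{\prod_{j(U)<j(U')}(U'-U)^{\eps_U\eps_{U'}}}{\prod_{\{U,U'\}}(U+U')^{\eps_U\eps_{U'}}\prod_{\eps_U=1}2U}\prod_Uf_{j(U)}(U)^{\eps_U}\frac{\mathrm dU}{2\pi\I}.
\end{multline*}
Here $\Delta=\sum_i(Z_i^1-W_i^1)$, and the contours are $\{v(y)+b+\I y:y\in\R\}$, with $b=b_j$ for $W^j$ and $b=b_j'$ for $Z^j$. This expression does not involve $q$, $t$ or $\varrho$. The bounds of Step 2 are locally uniform in $x$, so $\mathcal F$ is continuous.
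\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}\label{sec:proofB}

Let $\mathsf X^n$ and $\mathsf X$ be the left and right sides in the theorem. By passing to subsequences, we may assume that either $m_1\ge n^{1/4}$ for all $n$, or $m_1<n^{1/4}$ for all $n$.

Suppose first that $m_1\ge n^{1/4}$. Let $V_n$ be uniform on $\{0,\delta,\dots,(L-1)\delta\}$ and let $V$ be uniform on $[0,1]$, both independent of everything else. Let $\mathbf e$ be the first coordinate vector of $\R^p$. In the model of Theorem \ref{thm:known} we have $\OO_{[s]}=\mathbf 1_{\la_1\le s}$, so $E_n$ is the distribution function of $\mathsf X^n-V_n\mathbf e$. By that theorem and Proposition \ref{prop:universal}, $\mathcal F$ is the distribution function of $\mathsf X-V\mathbf e$.

Now take general $q,t,\varrho$. By \eqref{eq:indicator}, $\OO_{[s]}(\la)-\mathbf 1_{\la_1\le s}$ tends to $0$ uniformly as $|\la_1-s|\to\infty$. Since $\delta\to0$ and $\mathcal F$ is continuous, Proposition \ref{prop:universal} implies that $\mathsf X^n-V_n\mathbf e\Rightarrow\mathsf X-V\mathbf e$. In particular $\mathsf X^n$ is tight. The characteristic function of $V$ has only isolated zeros, so every limit point of $\mathsf X^n$ has the law of $\mathsf X$.

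Suppose next that $m_1<n^{1/4}$, so that $\tau_1=0$. Let $m'=\lceil n^{1/4}\rceil$. A skew Macdonald function vanishes unless its two partitions are nested, so $\la^{n,m_1}\subset\la^{n,m'}$. Taking $p=2$, $X_2'=\varrho^{m'}$ and $Y_2'$ trivial in \eqref{eq:process} also gives a coupling in which $\la^{n-m',m_1+m'}\subset\la^{n,m_1}$.

By the first case, the rescaled first parts of the two outer partitions converge to $\mathcal A^\varpi(0)$. The three centering constants differ by $O(n^{1/4})=o(1/\delta)$. Hence the rescaled $\la_1^{n,m_1}$ converges to $\mathcal A^\varpi(0)$ as well. Two ordered sequences of random variables with the same limit law have a difference that tends to $0$ in probability. Thus $\delta(\la_1^{n,m'}-\la_1^{n,m_1})\to0$ in probability, and we may replace $m_1$ by $m'$. \qed

\subsection{The supercritical regime: proof of Theorem \ref{thm:C}}

Parts (1) and (2) are the case $p=1$, $m_1=0$ of Theorem \ref{thm:B}, combined with the last sentence of Theorem \ref{thm:known}.

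For part (3), let $s=\lfloor\mu n+x\nu\sqrt n\rfloor$. By \eqref{eq:indicator}, it suffices to show that $\EE[\OO_{[s]}(\la^{n,0})]=\sum_kT_k$ converges to $\PP(\mathcal N\le x)$, where $\mathcal N$ is a standard Gaussian. We use \eqref{eq:Tk} with $p=1$, with $\mathsf S_{\sqrt q}$ in place of $\mathsf S_\zeta$ and $F(u)u^{-s}$ in place of $F(u)$.

Put $g(\xi)=H(\xi)-H(-\xi)-\mu\xi$. Then
\[
|F(e^\xi)e^{-s\xi}|=e^{n\Re g(\xi)+O(\sqrt n)}\,|\phi(\ao e^{-\xi})|^{-1}.
\]
By Lemma \ref{lem:H}, $g''>0$ on $(0,r_*]$. Since $g'(r_*)=0$, the function $g$ decreases strictly on $[0,r_*]$. We also have $\Re g(\I\theta)=0$. Integrating the first inequality of Lemma \ref{lem:H} gives
\begin{equation}\label{eq:gmono}
\Re\big(g(r+\I\theta)-g(r'+\I\theta)\big)\le g(r)-g(r')\qquad(0\le r'<r),
\end{equation}
with strict inequality for $0<|\theta|\le\pi$. In the annulus $1\le|u|<1/r(\varrho)$, the zeros and poles of $F$ come from $\phi(\ao/u)$. They are simple, finite in number, and lie among the points $\ao q^l$ and $\ao tq^l$ with $l\ge0$.

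\textbf{Step 1: fixed $k$.} Put the $z_i$ on the circle of radius $\ao e^{2/\sqrt n}$. Move the $w_i$ from radius $\ao e^{1/\sqrt n}$ to radius $1+1/n$. By \eqref{eq:ram}, the poles crossed by $w_i$ are simple, and they lie at $q^lz_i$ with $l\ge1$ or at $\ao q^l$ with $l\ge0$.

In each resulting term, the factors other than the exponentials are $O(n^C)$. By \eqref{eq:gmono}, the exponential factor of the pair $(z_i,w_i)$ is at most
\[
\exp\big(n(g(r_*)-g(\log|w_i|))+O(\sqrt n)\big).
\]
This is $O(e^{-cn})$ unless $w_i=\ao$, in which case it is $e^{O(\sqrt n)}$. Since $\mathsf C$ vanishes when two $w$ variables coincide, at most one of them takes the residue at $\ao$. Hence $T_k\to0$ for $k\ge2$, and
\[
T_1=-\oint\frac{\psi(z)}{z-\ao}\,\frac{e^{n(H(\log z)-H(-\log z))}z^{-s}}{e^{n(H(r_*)-H(-r_*))}\ao^{-s}}\,\frac{\mathrm dz}{2\pi\I}+o(1).
\]
Here $\psi(z)$ is the product of $\mathsf S_{\sqrt q}(z,\ao)$, of $\mathcal X$ at $w=\ao$, and of $\operatorname{Res}_{w=\ao}\phi(\ao/w)/\phi(\ao/z)$. It does not depend on $n$, it is holomorphic near the circle $|z|=\ao$, and $\psi(\ao)=1$.

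By \eqref{eq:gmono} and $g''(r_*)=\nu^2>0$, we have $\Re g(r+\I\theta)\le g(r)-c\theta^2$ for $r$ near $r_*$ and $|\theta|\le\pi$. Substitute $z=\ao e^{U/(\nu\sqrt n)}$. Dominated convergence gives
\[
T_1\to-\int_{2\nu+\I\R}e^{U^2/2-xU}\frac{\mathrm dU}{2\pi\I U}=-\PP(\mathcal N>x).
\]

\textbf{Step 2: the tail of the series.} Since $T_0=1$, it remains to prove that $|T_k|\le e^{Cn-cnk}$ for all $k$ and all large $n$. Fix a small $d>0$. Start from the circles $|w|=R$ and $|z|=Re^d$ with $R$ slightly larger than $\ao$, and decrease $R$ to $1+1/n$. Whenever a variable takes a residue, we \emph{park} its pair $(z_i,w_i)$: one variable stays at the pole, and the other stays on its current circle.

By Cauchy's formula, the integrand in the moving pairs keeps its form, with $F$ replaced by
\[
\tilde F(u)=F(u)\prod_{i\text{ parked}}\frac{u-z_i}{u-w_i}.
\]
The factor $\mathcal X$ has no singularity outside the unit circle, and $\mathsf S_{\sqrt q}$ is always evaluated at $|w/z|=e^{-d}>q$. So residues arise only when the $w$ circle crosses a zero of $\tilde F$, or the $z$ circle crosses a pole of $\tilde F$. At each crossing at most one variable takes the residue, because $\mathsf C$ vanishes when two of them coincide. There are two cases.
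\begin{itemize}
\item A residue in $w_i$ removes a zero of $\tilde F$ and creates one at $z_i$. The new zero is outside the $w$ circle and is never crossed by it.
\item A residue in $z_i$ removes a pole of $\tilde F$ and creates one at $w_i$. The modulus of the new pole is smaller by the factor $e^{-d}$.
\end{itemize}
Hence at most $M$ pairs are ever parked, where $M$ does not depend on $n$ or $k$, and we obtain at most $Ck^M$ terms.

Every parked variable has modulus $\rho e^{id}$, where $\rho>1$ is the modulus of a zero or pole of $F$ and $|i|\le M$. We choose $d$ so that these numbers are distinct for distinct $(\rho,i)$, and different from $1$ and $e^d$. Then $\tilde F$ has only simple zeros and poles in the region swept by the contours. Moreover, the parked variables contribute at most $e^{Cn}$, and their interaction with the moving variables is at most $C^k$.

There remain $k'\ge k-M$ moving pairs, on circles of radii $1+1/n$ and $(1+1/n)e^d$. The interaction with the parked variables is symmetric in the moving $w$ variables, so we may antisymmetrize as in \eqref{eq:sym}. Apply Proposition \ref{prop:key} with $r_0=1$, with $d$ in place of $\delta$, and with $\eta=1/n$. Together with \eqref{eq:cauchybound}, \eqref{eq:theta} and \eqref{eq:gmono}, this bounds each term by
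\[
e^{Cn}\,n^{Ck}\exp\Big(Cd^2k'^2-\tfrac12dk'^2+k'\big(ng(d)+O(\sqrt n)\big)\Big).
\]
The constant in front of $d^2$ does not depend on $d$. For small $d$ the terms in $k'^2$ therefore have a negative sum, and $g(d)<0$. This gives $|T_k|\le e^{Cn-cnk}$ and completes the proof. \qed

\begin{remark}\label{rem:second}
On the boundary, the second part has GSE fluctuations in all three regimes. Indeed, the only partition $\pi$ with even columns for which $Q_{\la/\pi}(\ao)$ can be nonzero is $\pi=(\la_2,\la_2,\la_4,\la_4,\dots)$. By \eqref{eq:identities}, the law of $\pi$ is proportional to $b_\pi^{\rm el}P_\pi(\varrho^n)$, which is the half-space Macdonald measure with $\ao=0$. So Theorem \ref{thm:C}(1) applies to $\la_2^{n,0}$ for every $\ao<1/r(\varrho)$.
\end{remark}

\end{document}
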